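\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\numberwithin{equation}{section}

\newcommand{\eps}{{\varepsilon}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}
\title[The Non-Integrable Dvoretzky Theorem]
{Failure of the Non-Integrable Dvoretzky Theorem in all dimensions above two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the Non-Integrable Dvoretzky Theorem for every $n\ge 3$, by families of
convex bodies that are almost as far from ellipsoids as John's theorem permits.
We also determine exactly which symmetries topology does force.
\end{abstract}

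\maketitle

\section*{Introduction}

By Dvoretzky's theorem \cite{Dv}, among the $n$-dimensional central sections of a
symmetric convex body in $\R^N$ there is a nearly round one, provided that $N$ is large.
The sections form a continuous family of convex bodies $B_V\subset V$, where $V$ runs
over the Grassmannian $G(n,N)$. The {\it Non-Integrable Dvoretzky Theorem} is the
conjectural statement that every continuous family of this kind has a nearly round member
when $N$ is large, whether or not it comes from a body in $\R^N$.
In this paper we show that this is false for all $n\ge 3$, we measure how badly it
fails, and we find what survives of it.

The question goes back to M.~Gromov. For $n=2$ the answer is positive \cite{Mi}, and
V.~Makeev obtained a number of related results; see \cite{BIT} for the history.
D.~Burago, S.~Ivanov and S.~Tabachnikov \cite{BIT} found counterexamples for odd $n$ and
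for $n=4$, and suggested that there should be counterexamples in the other even dimensions
too. Their families stay at some unspecified distance $\delta(n)>0$ from the round ball.
They also proved that every family has a member with approximate toric symmetry.
V.~Dol'nikov and R.~Karasev \cite{DK} then showed that even dimensions are really
different: if $n$ is twice a prime power, the statement is true for families of ellipsoids.
As far as we know, the even dimensions $n\ge 6$ have remained open. For sections of
a single body, B.~Klartag and T.~Novikov \cite{KN} used topology to produce approximate
symmetries, and B.~Klartag and S.~Moshe \cite{KM} recently obtained a polynomial
bound in Dvoretzky's theorem by a probabilistic argument.

Let us state the results. For an origin-symmetric convex body $B$, let $D(B)$ be its
Banach--Mazur distance from the Euclidean ball, that is, the least $\lambda$ such that
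${\mathcal E}\subset B\subset\lambda{\mathcal E}$ for a centered ellipsoid $\mathcal E$.
A lower bound on $D(B)$ separates $B$ from all ellipsoids, and in particular
from round balls.

\begin{theorem}\label{main}
There is an absolute constant $\delta>0$ with the following property. For all
$N\ge n\ge 3$ there is a continuous family of origin-symmetric convex bodies
$B_V\subset V$, $V\in G(n,N)$, such that for every $V$
$$
 D(B_V)\ge \max\Big\{1+\delta,\ \frac14\sqrt{\frac{n}{\log n}}\Big\}.
$$
Moreover, for every $V$, every $k\ge 1$ and every $k$-dimensional subspace $L\subset V$,
\begin{equation}\label{sections}
 D(B_V\cap L)\ge \frac14\sqrt{\frac{k}{\log n}} .
\end{equation}
\end{theorem}

John's theorem gives $D(B)\le\sqrt n$ for every $B$, so the exponent $1/2$ is optimal.
For sections the order of magnitude is exact. Indeed, V.~Milman and G.~Schechtman \cite{MS}
proved that for $\log n\le k<n$ every $n$-dimensional symmetric convex body has a
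$k$-dimensional central section with $D\le C\sqrt{k/\log(1+n/k)}$. Hence, in the range
$\log n\le k\le n^{1-\alpha}$, the bound \eqref{sections} is best possible up to a factor
depending only on $\alpha>0$. In this range, the freedom to choose a body from a family over
an arbitrarily large Grassmannian gains only a constant factor over having one body.

The idea of the construction is simple. Put $m=[n/2]$. By a {\it splitting} of an
$n$-dimensional Euclidean space we mean an unordered orthogonal decomposition into $m$
planes and, if $n$ is odd, a line. If one could split all $V\in G(n,N)$ continuously,
the products of the unit balls of the summands would form a family with $D$ of order
$\sqrt n$. This cannot be done for large $N$. Splittings do exist locally, and the
corresponding bodies can be glued by a partition of unity, but the estimate deteriorates with
the number of charts. The obvious bound on this number, $\dim G(n,N)+1$, grows with $N$.
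Our main topological result is a bound that does not depend on $N$ and is polynomial in~$n$.

\begin{theorem}\label{cover}
For all $N\ge n\ge 3$, the Grassmannian $G(n,N)$ can be covered by at most $n^7/10$
open sets, on each of which a splitting of $V$ can be chosen continuously.
\end{theorem}

We now turn to what remains true. Call a closed subgroup $H\subset O(n)$ {\it forced}
if for every $\eps>0$ there is $N$ such that the following holds: for every continuous family
of convex bodies $B_V\subset V$, $V\in G(n,N)$, contained in the unit ball, there are $V$ and a
linear isometry $\varphi:\R^n\to V$ such that $\varphi^{-1}(B_V)$ is within Hausdorff
distance $\eps$ of an $H$-invariant convex set. For example, the maximal torus is forced
by \cite{BIT}.

The stabilizer of the coordinate splitting of $\R^n$ is
$\Gamma=\Gamma_0\rtimes\Sigma$. Here $\Gamma_0=O(2)^m$, and $\Sigma$ is the group $S_m$ of
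permutations of the planes if $n$ is even, and $S_m\times O(1)$ if $n$ is odd. For a prime $p$,
let $\Sigma_p$ be a Sylow $p$-subgroup of $\Sigma$, and put
$\Gamma_p=\Gamma_0\rtimes\Sigma_p$.

\begin{theorem}\label{forced}
Let $n\ge 3$. A closed subgroup of $O(n)$ is forced if and only if it is conjugate to
a subgroup of $\Gamma_p$ for some prime $p$. If only families of origin-symmetric bodies are
allowed, the same is true with $\pm\Gamma_p=\Gamma_p\cdot\{Id,-Id\}$ in place of $\Gamma_p$.
\end{theorem}

Thus in dimension 3 one gets the symmetries of a circular cylinder and nothing else.
In dimension 6 there are two maximal forced groups up to conjugacy, $O(2)\wr\Z_3$ and
$(O(2)\wr\Z_2)\times O(2)$. The ``if'' part of the theorem follows from the Borsuk--Ulam
theorem for $p$-toral groups, used as in \cite{DK}; the new part is the converse.

Sections \ref{prep} and \ref{acyclic} contain the topology. Theorems \ref{main} and
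\ref{cover} are proved in Section \ref{counter}, and Theorem \ref{forced} in
Section \ref{symm}. In Section \ref{poly} we show that a theorem of \cite{DK} on systems
of quadratic forms extends to no other dimension $n\ge3$ and to no higher even degree.

We owe to \cite{BIT} the plan of producing a section from a contractible space that maps
equivariantly to a finite join. The contractible spaces there are telescopes of the maps of Floyd
and of Hsiang and Hsiang. Ours are built one orbit type at a time, by a method developed by
R.~Oliver \cite{Ol} and by S.~Jackowski, J.~McClure and R.~Oliver \cite{JMO};
see also \cite{LN} for finite groups. In \cite{JMO} it is proved that every compact Lie group
acts on a finite-dimensional mod $p$ acyclic complex with $p$-toral stabilizers. That theorem
could replace Section \ref{acyclic} in the qualitative statements. For the estimates we need
a polynomial bound on the dimension, and we get it by using a different class of stabilizers,
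defined by linear algebra.

We do not know whether the logarithm can be removed from the first inequality of
Theorem \ref{main}.

\section{Preparations}\label{prep}

This section collects the equivariant topology that we need. All groups are compact
Lie groups, and all subgroups are closed.

A {\it $G$-complex} is a $G$-CW complex, possibly infinite, with cells $G/H\times D^i$.
The largest $i$ that occurs is denoted by $\dim_G X$. When attaching cells, we always deform
the attaching maps into the appropriate skeleton. We use two standard facts.
First, the fixed point set $X^H$ is a $W$-complex for $W=N_G(H)/H$, and
$\dim_W X^H\le\dim_G X$; this is because $(G/K)^H$ consists of finitely many $W$-orbits
\cite[II.5.7]{Br}. Second, if $Q\subset G$ is finite, then $X$ is $Q$-homotopy equivalent to
a $Q$-complex of dimension at most $\dim_G X+\dim G$, see \cite{Il}.

As in \cite{BIT}, $F^{(r)}$ is the join of $r$ copies of a $G$-space $F$, and $EF\to BG$
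is the bundle with fiber $F$ associated with the universal principal $G$-bundle. Points of
$F^{(r)}$ are written as $(t_1x_1,\dots,t_rx_r)$, where $x_i\in F$, $t_i\ge0$ and $\sum t_i=1$.

\begin{lemma}\label{section}
Let $F$ be a compact $G$-manifold, and let $X_1,\dots,X_s$, $s\ge 2$, be non-empty connected
$G$-complexes with $\dim_G X_i\le e_i$, all of whose stabilizers have fixed points in $F$.
Suppose that over each of the fields $\Q$ and $\F_p$ at least one $X_i$ is acyclic.
Then the bundle $EF^{(r)}\to BG$ has a section for $r=\sum(e_i+1)$.
\end{lemma}

\begin{proof}
If $F^H\ne\emptyset$, then $(F^{(e+1)})^H=(F^H)^{(e+1)}$ is $(e-1)$-connected. Hence an
equivariant map $X_i\to F^{(e_i+1)}$ can be constructed by induction over skeleta. The join
of these maps sends $X=X_1*\dots*X_s$ to $F^{(r)}$.

The space $X$ is simply connected. By the K\"unneth formula for joins, it is acyclic over
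$\Q$ and over every $\F_p$, and therefore over $\Z$. So all its homotopy groups vanish, and
the bundle $EX\to BG$ has a section. Compose it with the map $EX\to EF^{(r)}$.
\end{proof}

Fix a prime $p$. Until the end of Section \ref{acyclic}, homology has coefficients in $\F_p$.
A space is {\it $p$-acyclic} if it has the homology of a point; in particular, it is not empty.

A group $P$ is {\it $p$-toral} if its identity component is a torus and its group of
components is a $p$-group. If $P$ acts smoothly on a closed manifold $M$, then
$\chi(M^P)\equiv\chi(M)\pmod p$. In particular, if $p\nmid\chi(G/K)$, then every $p$-toral
subgroup of $G$ is conjugate to a subgroup of $K$.
By a {\it Sylow subgroup} of $G$ we mean a $p$-toral subgroup $S$ with $p\nmid\chi(G/S)$.
It always exists: if $T$ is a maximal torus, then $\chi(G/N_G(T))=1$, and one takes the
preimage of a Sylow $p$-subgroup of the finite group $N_G(T)/T$. Thus every $p$-toral
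subgroup lies in a Sylow subgroup. An epimorphism from $G$ to a finite $p$-group remains
surjective on $S$, since the index of the image of $S$ divides $\chi(G/S)$.

Let $Y$ be a $W$-complex and $L\subset W$ a subgroup. Let $Y_L=(EW\times Y)/L$ be the Borel
construction, where $EW$ is a contractible free $W$-space, and let $CY$ be the cone over $Y$
(a point if $Y$ is empty). Put
$$
 h_i^L(Y)=H_{i+1}((CY)_L,Y_L).
$$
There is a spectral sequence
\begin{equation}\label{ss}
 E^2_{a,b}=H_a(BL;\widetilde H_b(Y))\ \Longrightarrow\ h^L_{a+b}(Y),
\end{equation}
and for a pair of $L$-complexes or $W$-complexes $Y\subset Y'$ there is an exact sequence
\begin{equation}\label{les}
 \dots\to h_i^L(Y)\to h_i^L(Y')\to H_i(Y'_L,Y_L)\to h_{i-1}^L(Y)\to\cdots .
\end{equation}

\begin{lemma}\label{vanish}
Let $Y$ be a $W$-complex such that $Y^Q$ is $p$-acyclic for every non-trivial finite
$p$-subgroup $Q\subset W$. Let $d\ge\max\{2,\ \dim_W Y+\dim W\}$. Then $h_i^L(Y)=0$
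for all $i>d$ and all subgroups $L\subset W$.
\end{lemma}

\begin{proof}
Suppose first that $L$ is a finite $p$-group. We may replace $Y$ by an $L$-complex of
dimension at most $d$. If $L$ is trivial, the claim is clear. Otherwise let $Z$ be the union
of the subcomplexes $Y^Q$ over all non-trivial $Q\subset L$. Any intersection of these
subcomplexes is again one of them, so $Z$ is $p$-acyclic by the Mayer--Vietoris sequence.
Hence $h_*^L(Z)=0$ by \eqref{ss}. Since $L$ acts freely outside $Z$, the sequence \eqref{les}
gives
$$
 h_i^L(Y)=H_i(Y_L,Z_L)=H_i(Y/L,Z/L)=0\qquad\text{for } i>d .
$$

Next, let $L$ be $p$-toral, with identity component $T$. The quotient of $T$ by its
$p$-power torsion is uniquely $p$-divisible. So the extension $T\to L\to L/T$ is given by a
cocycle whose finitely many values have $p$-power order. Therefore, for large $j$, there are
finite $p$-subgroups $L_j\subset L_{j+1}\subset\dots$ of $L$ with
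$$
 L_jT=L,\qquad L_j\cap T=\{t\in T: t^{p^j}=1\}.
$$
Each $L/L_j$ is a torus, and the projection $L/L_j\to L/L_{j+1}$ can be identified with the
$p$th power map of $T$. This map is zero on reduced homology. Passing to the direct limit in the
Serre spectral sequences of the bundles $Y_{L_j}\to Y_L$, whose fibers are $L/L_j$, we get
$\varinjlim H_*(Y_{L_j})=H_*(Y_L)$. The same holds for $CY$. Thus
$h_i^L(Y)=\varinjlim h_i^{L_j}(Y)=0$ for $i>d$.

Finally, let $L$ be arbitrary, and let $S$ be a Sylow subgroup of $L$. The projection
$((CY)_S,Y_S)\to((CY)_L,Y_L)$ is a bundle with fiber $L/S$. The Becker--Gottlieb transfer
\cite{BG} followed by this projection is multiplication by $\chi(L/S)$, which is invertible
in $\F_p$. So $h_i^S(Y)\to h_i^L(Y)$ is onto, and the previous case applies.
\end{proof}

The next lemma is a converse to Smith's theorem, with control of the dimension. Its proof
follows Wall's argument for finite-dimensionality of complexes \cite{Wa}.

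\begin{lemma}\label{kill}
Under the assumptions of Lemma \ref{vanish}, $Y$ can be made $p$-acyclic by attaching
free cells $W\times D^i$ with $i\le d+1$.
\end{lemma}

\begin{proof}
Let $W_0$ be the identity component of $W$, and $\pi=W/W_0$. If $L\supset W_0$, then a free
cell $W\times D^i$ contributes to the relative group in \eqref{les} only in degree $i$, with
one generator for each coset of $L$. Hence the property
\begin{equation}\label{high}
 h_i^L(Y)=0\quad\text{for all $i>d$ and all $L\supset W_0$},
\end{equation}
which holds by Lemma \ref{vanish}, is preserved when we attach free cells $W\times D^i$ with
$i\le d$. Attach such cells, killing homotopy groups one after another, to make $Y$ non-empty and
$(d-1)$-connected. We keep the notation $Y$ for the new complex.

We claim that the $\F_p[\pi]$-module $A=H_d(Y)$ is projective. Let $\pi_p$ be a Sylow
$p$-subgroup of $\pi$, and $L$ its preimage in $W$. The rows $b<d$ of \eqref{ss} vanish. Therefore
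$E^2_{1,d}=H_1(BL;A)=H_1(\pi_p;A)$ is a quotient of $h^L_{d+1}(Y)=0$. The ring $\F_p[\pi_p]$
is local with nilpotent maximal ideal, so the vanishing of $H_1(\pi_p;A)$ implies that $A$ is
free over it; no finite generation is needed here. As the index of $\pi_p$ is prime to $p$,
the claim follows.

By the Eilenberg swindle, there is a free $\F_p[\pi]$-module $\Phi$ such that $A\oplus\Phi$
is free. For each element of a basis of $\Phi$, attach a cell $W\times D^d$ by the map
$(w,x)\mapsto wy_0$, where $y_0$ is a chosen point of the 0-skeleton. The old complex is an
equivariant retract of the new one, so $A$ is replaced by $A\oplus\Phi$. The connectivity and
\eqref{high} are preserved. Thus we may assume that $A$ is free.

By \eqref{ss} and \eqref{high}, $h_d^{W_0}(Y)=A$, and $h_i^{W_0}(Y)=0$ for $i\ne d$.
By the Hurewicz theorem, the elements of an $\F_p[\pi]$-basis of $A$ are represented by maps
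$S^d\to Y$. Use these maps to attach cells $W\times D^{d+1}$, and call the result $Y'$.
The homology $H_*(Y'_{W_0},Y_{W_0})$ is concentrated in degree $d+1$, and the boundary map in
\eqref{les} takes it isomorphically onto $A$. Hence $h_*^{W_0}(Y')=0$.
If $b$ were the least degree with $\widetilde H_b(Y')\neq 0$, then \eqref{ss} would give
$h_b^{W_0}(Y')=\widetilde H_b(Y')\ne 0$, because $BW_0$ is simply connected.
So $Y'$ is $p$-acyclic.
\end{proof}

\section{Acyclic complexes of small dimension}\label{acyclic}

Here we apply Lemma \ref{kill} repeatedly, going from large stabilizers to small ones.
Each application raises the dimension, so the chains of stabilizers have to be short. We ensure
this by using only pointwise stabilizers of linear subspaces in one fixed representation.

\begin{proposition}\label{complex}
Let $\dim G\ge2$, and let $K\subset G$ be the stabilizer of a non-zero vector in a real
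representation $U$ of $G$ of dimension $\ell$. If $p\nmid\chi(G/K)$, then there is a $p$-acyclic
$G$-complex $X$ with
$$
 \dim_G X\le \ell\,(\dim G+1),
$$
all of whose stabilizers are conjugate to subgroups of $K$.
\end{proposition}

\begin{proof}
For a subgroup $H\subset G$, put $\rho(H)=\dim U^H$, and let $\overline H$ be the group of all
elements that fix $U^H$ pointwise. Then $H\subset\overline H$ and $U^{\overline H}=U^H$, and
the operation $H\mapsto\overline H$ is monotone and idempotent. Call $H$ {\it saturated} if
$H=\overline H$. Clearly,
\begin{equation}\label{drop}
 \text{if $H$ is saturated and $H\subsetneq H'$, then $\rho(H')<\rho(H)$.}
\end{equation}
Note also that $X^H=X^{\overline H}$ whenever all stabilizers of $X$ are saturated.

A $p$-toral subgroup $P$ fixes a point of $G/K$, that is, a vector in the orbit of the given one.
Hence $1\le\rho(P)\le\ell$, and $\overline P$ is conjugate to a subgroup of $K$.
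Let ${\mathcal S}_j$ be the set of all groups $\overline P$ with $P$ $p$-toral and $\rho(P)=j$.
We construct $G$-complexes $\emptyset=X_0\subset X_1\subset\dots\subset X_\ell$ such that

(i) the stabilizers of $X_j$ belong to ${\mathcal S}_1\cup\dots\cup{\mathcal S}_j$, and
$\dim_G X_j\le j(\dim G+1)$;

(ii) $X_j^P$ is $p$-acyclic for every $p$-toral $P$ with $\rho(P)\le j$.

\noindent
Then $X=X_\ell$ is the required complex, by (ii) applied to the trivial group.

For $j=0$ there is nothing to check. Suppose that $X_{j-1}$ has been constructed.
Let $H=\overline P\in{\mathcal S}_j$, $W=N_G(H)/H$ and $Y=X_{j-1}^H$. Let us verify the
assumption of Lemma \ref{vanish}. Take a non-trivial finite $p$-subgroup $Q\subset W$.
Let $H'\subset N_G(H)$ be its preimage, and let $P'$ be a Sylow subgroup of $H'$ containing $P$.
Since $P'$ maps onto $Q$, we have $H'=P'H$. The group $\overline{P'}$ contains both $P'$ and
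$\overline P=H$, so
$$
 P'\subset H'\subset\overline{P'} .
$$
It follows that $Y^Q=X_{j-1}^{H'}=X_{j-1}^{P'}$, and that $\rho(P')=\rho(H')$. The latter
number is less than $j$ by \eqref{drop}. So $Y^Q$ is $p$-acyclic by the induction hypothesis.

Apply Lemma \ref{kill} with $d=(j-1)(\dim G+1)+\dim G$. It makes $Y$ $p$-acyclic by
successively attaching cells $W\times D^i$ with $i\le j(\dim G+1)$. Each cell is determined
by a map of $S^{i-1}$ to the complex obtained so far. Use the same maps to attach cells
$G/H\times D^i$ to $X_{j-1}$. Since $(G/H)^H=W$, this has exactly the required effect on the
$H$-fixed set. Do this for one $H$ from every conjugacy class in ${\mathcal S}_j$, and let $X_j$
be the union of the resulting complexes.

Property (i) is clear. A cell of type $G/H$, $H\in{\mathcal S}_j$, has no points fixed by a group
with $\rho<j$. By \eqref{drop}, it has no points fixed by a member of ${\mathcal S}_j$ that is not
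conjugate to $H$. Therefore, for $p$-toral $P$, we have $X_j^P=X_{j-1}^P$ if $\rho(P)<j$, while for
$\rho(P)=j$ the set $X_j^P=X_j^{\overline P}$ is $p$-acyclic by construction. This proves (ii).
\end{proof}

\section{Counterexample in all dimensions}\label{counter}

We are ready to prove Theorems \ref{main} and \ref{cover}. From now on $n\ge3$, $G=O(n)$ and
$BG=G(n,\infty)$. Let $F=O(n)/\Gamma$ be the manifold of splittings of $\R^n$, and let
$\mathcal P$ be the set of prime divisors of $2\cdot m!$. It has at most $m$ elements.

\begin{lemma}\label{splittings}
One has $\chi(F)=1$, and $F$ is acyclic over $\Q$ and over $\F_p$ for $p\notin\mathcal P$.
The group $\Gamma$ is the stabilizer of a quartic form on $\R^n$.
\end{lemma}

\begin{proof}
The first statement is classical. The group $\Gamma$ is the normalizer of the maximal torus
$T=SO(2)^m$, so $\chi(F)=1$. The flag manifold $SO(n)/T$ covers $F$, and the number of sheets
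divides $2^m m!$. The flag manifold has only even-dimensional cells. By the transfer, the homology of
$F$ over the fields in question is concentrated in even degrees. Its total dimension is therefore
$\chi(F)=1$.

For a splitting $\sigma$ and an even $d\ge 4$, put
\begin{equation}\label{q}
 q_{\sigma,d}(x)=\sum_{\Pi\in\sigma}|\pr_\Pi x|^d,
\end{equation}
where $\pr_\Pi$ is the orthogonal projection to the summand $\Pi$. On the unit sphere
$q_{\sigma,d}\le1$, with equality precisely on the summands. So the form $q_{\sigma,4}$ has the
same stabilizer as $\sigma$.
\end{proof}

\begin{proposition}\label{genus}
For some $r\le n^7/10$, the bundle $EF^{(r)}\to G(n,\infty)$ has a section.
\end{proposition}

\begin{proof}
The space of quartic forms has dimension $\binom{n+3}{4}\le n^4/5$, and
$\dim G+1\le n^2/2$. For each $p\in\mathcal P$, Proposition \ref{complex} with $K=\Gamma$ gives
a $p$-acyclic $G$-complex with $\dim_G\le n^6/10$ whose stabilizers have fixed points in $F$.
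Apply Lemma \ref{section} to these complexes together with $F$ itself, which is a single orbit
and is acyclic over all the remaining prime fields. We get a section with
$$
 r\le 1+\frac n2\Big(\frac{n^6}{10}+1\Big)\le\frac{n^7}{10}. \qedhere
$$
\end{proof}

Such a section assigns to every $V\in G(n,N)$, continuously, a weighted collection
$(t_1\sigma_1,\dots,t_r\sigma_r)$ of splittings of $V$. The open sets $\{t_i>0\}$ cover $G(n,N)$,
and $\sigma_i$ is continuous on the $i$th set. This proves Theorem \ref{cover}.
In the terminology of \cite{Sv}, the genus of the bundle $EF\to BO(n)$ is at most $n^7/10$.

To pass to convex bodies we use a standard Gaussian estimate, familiar from the study of
sections of a cube.

\begin{lemma}\label{gauss}
Let $B$ be the unit ball of a norm on a $k$-dimensional space $L$ of the form
$\|x\|=\max_{1\le j\le M}|A_jx|$, where the maps $A_j:L\to\R^2$ are linear. Then
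$$
 D(B)^2\ge \frac{k}{2+2\log M}.
$$
If $k\ge 3$, then also $D(B)>1$.
\end{lemma}

\begin{proof}
Choose a Euclidean norm $|\cdot|_0$ on $L$ with $\|x\|\le|x|_0\le D(B)\|x\|$, and let $\xi$ be the
standard Gaussian vector for this norm. Each $A_j$ is a contraction of rank at most 2. So
$|A_j\xi|$ does not exceed the length of the orthogonal projection of $\xi$ to a subspace of
dimension at most 2, and ${\mathbf P}(|A_j\xi|^2>u)\le e^{-u/2}$. Consequently
$$
 {\mathbf E}\|\xi\|^2\le\int_0^\infty\min\{1,Me^{-u/2}\}\,du=2+2\log M .
$$
The inequality follows, because $k={\mathbf E}|\xi|_0^2\le D(B)^2\,{\mathbf E}\|\xi\|^2$.

If $D(B)=1$, then $L$ is the union of the finitely many quadrics $|A_jx|^2=|x|_0^2$.
One of them must be all of $L$, and then $k\le2$.
\end{proof}

For a point $z=(t_1\sigma_1,\dots,t_r\sigma_r)$ of $F^{(r)}$, define
$$
 \|x\|_z=\max_{1\le i\le r}\ \max_{\Pi\in\sigma_i}\ t_i\,|\pr_\Pi x|,\qquad x\in\R^n .
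$$
This is a norm, since some $t_i$ is positive. Its unit ball $B_z$ depends on $z$ continuously and
$O(n)$-equivariantly. Hence the section from Proposition \ref{genus} gives a continuous family of
origin-symmetric convex bodies $B_V$ over every $G(n,N)$, each of them isometric to some $B_z$.

The restriction of $\|\cdot\|_z$ to any subspace has the form considered in Lemma \ref{gauss},
with $M\le rn\le n^8/10$. Then $2+2\log M\le16\log n$, and we obtain \eqref{sections}, including
the case $L=V$. It remains to find $\delta$. For all sufficiently large $n$, the estimate just
proved gives $D(B_V)\ge2$. For each of the finitely many other $n\ge3$, the function
$z\mapsto D(B_z)$ is continuous and greater than 1 on the compact space $F^{(r)}$, which does not
depend on $N$. So its minimum is greater than 1. Theorem \ref{main} is proved.

\section{Forced symmetries}\label{symm}

In this section we prove Theorem \ref{forced}. For the ``only if'' part we build one family
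in which the symmetry group of every body is conjugate to a subgroup of some $\Gamma_p$.
Combining several bodies may create new symmetries. To prevent this, we record the different
factors of a join in spherical harmonics of different degrees.

Following \cite{BIT}, we write $P_n^d\subset L^2(S^{n-1})$ for the space of spherical polynomials
of degree at most $d$, and $\pi_n^d$ for the orthogonal projection onto it. The support function
of a convex set $A$ is denoted by $h_A$.

\begin{lemma}\label{harm}
Let $\Gamma_0\subset K\subset\Gamma$. For every $d$ there is a spherical polynomial
orthogonal to $P_n^d$ whose stabilizer in $O(n)$ equals $K$.
\end{lemma}

\begin{proof}
Choose a unit vector $x$ whose projections to the summands of the coordinate splitting have distinct
non-zero lengths. Its stabilizer in $\Gamma$ lies in $\Gamma_0$. The orbit $Kx$ is a finite union
of $m$-dimensional tori, disjoint from the unit circles of the $m$ coordinate planes. Let $\mu$ be
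the sum of the uniform probability measures on these circles and the $K$-invariant measure of total
mass $1/2$ on $Kx$. It is $K$-invariant, and it is singular because $m<n-1$.

Suppose that $g\in O(n)$ preserves $\mu$. Then $g$ permutes the components of the support and
preserves their masses. So it permutes the circles, whence $g\in\Gamma$. It also preserves $Kx$,
whence $g\in K\Gamma_0=K$.

Let $\mu_j$ be the component of $\mu$ in the space of spherical harmonics of degree $j$. If $g$ fixes
$\mu_j$ for all $j>d$, then the signed measure $g\mu-\mu$ has a density belonging to $P^d_n$.
Being singular, it is zero. Thus $K$ is the intersection of the stabilizers of the $\mu_j$, $j>d$.
A decreasing sequence of closed subgroups of $O(n)$ stabilizes, so $K$ is the stabilizer of
$\mu_{d+1}+\dots+\mu_{d'}$ for some $d'>d$.
\end{proof}

Let $\Lambda$ be the disjoint union of the manifolds $O(n)/\Gamma_p$, $p\in\mathcal P$.

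\begin{lemma}\label{sylow}
For some $s=s(n)$, the bundle $E\Lambda^{(s)}\to G(n,\infty)$ has a section.
\end{lemma}

\begin{proof}
Let $p\in\mathcal P$. By Lemma \ref{harm}, $\Gamma_p$ is the stabilizer of a non-zero vector in a
finite-dimensional representation. The number $\chi(O(n)/\Gamma_p)=[\Sigma:\Sigma_p]$ is prime to $p$.
So Proposition \ref{complex} gives a finite-dimensional $p$-acyclic $O(n)$-complex whose stabilizers
have fixed points in $\Lambda$. To apply Lemma \ref{section}, we need one more complex for the other
fields.

Put $R=\Z[1/(2\cdot m!)]$. Let $Z$ be a simply connected 2-dimensional free $\Sigma$-complex. Its
cellular chains with coefficients in $R$ form an exact sequence
$$
 0\to H_2(Z;R)\to C_2\to C_1\to C_0\to R\to 0 .
$$
The order of $\Sigma$ is invertible in $R$, so $R$ is a projective $R[\Sigma]$-module. Hence the
sequence splits, and $H_2(Z;R)$ is projective. As in the proof of Lemma \ref{kill}, we make this module
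free by attaching free 2-cells. After multiplication by units of $R$, the elements of a basis are
represented by spheres. Attaching free 3-cells along these spheres, we obtain a 3-dimensional
$R$-acyclic free $\Sigma$-complex $Z'$.

Let $\Gamma$ act on $Z'$ through $\Sigma$. All stabilizers of the $O(n)$-complex $O(n)\times_\Gamma Z'$
are conjugate to $\Gamma_0\subset\Gamma_2$. This complex is a bundle over $F$ with fiber $Z'$. By
Lemma \ref{splittings}, it is acyclic over $\Q$ and over $\F_p$ for $p\notin\mathcal P$, as needed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forced}]
By Lemma \ref{harm}, we can choose integers $0=d_0<d_1<\dots<d_s$ and, for $1\le i\le s$ and
$p\in\mathcal P$, polynomials $f_{i,p}\in P_n^{d_i}$ that are orthogonal to $P_n^{d_{i-1}}$ and have
stabilizer $\Gamma_p$. To a point $z=(t_1g_1\Gamma_{p_1},\dots,t_sg_s\Gamma_{p_s})$ of $\Lambda^{(s)}$
assign the polynomial
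$$
 f_z=\sum_{i=1}^s t_i\,g_if_{i,p_i}.
$$
This assignment is well defined, continuous and equivariant. The summands lie in mutually orthogonal
$O(n)$-invariant subspaces. Therefore the stabilizer of $f_z$ is contained in
$g_i\Gamma_{p_i}g_i^{-1}$ whenever $t_i>0$.

The functions $f_z$ are uniformly bounded in $C^2$. So, for a small $\eta>0$, each $(1+\eta f_z)/2$ is
the support function of a convex body in the unit ball. These bodies form a compact $O(n)$-invariant
set $\mathcal C$. By Lemma \ref{sylow}, over every $G(n,N)$ there is a continuous family of bodies
isometric to members of $\mathcal C$. If $H$ is forced, then $\mathcal C$ contains bodies arbitrarily
close to $H$-invariant sets. By compactness it contains an $H$-invariant body. Hence $H$ lies in a
conjugate of some $\Gamma_p$. In the origin-symmetric case, choose $f_{i,p}$ with stabilizer
$\pm\Gamma_p$. Then all $f_z$ are even, and the same argument applies.

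For the converse we quote two results. The first is the Borsuk--Ulam theorem for $p$-toral groups
(\cite{Ba,CM}; we use the form given in \cite[Lemma 1]{DK}): {\it for a $p$-toral group $P$ and
a finite-dimensional representation $U$ of $P$, there is $c$ such that the image of every equivariant
map from a $c$-connected free $P$-space to $U$ meets $U^P$.} The second is
\cite[Proposition 4.1]{BIT}: {\it for a closed subgroup $K\subset O(n)$ and $\eps>0$, there is $d$ such
that a compact convex subset $A$ of the unit ball is $\eps$-close to a $K$-invariant convex set
as soon as $\pi_n^d(h_A)$ is $K$-invariant.}

The group $P=T\rtimes\Sigma_p$ is $p$-toral, and it has the same orbits in $\R^n$ as $\Gamma_p$. It acts
freely on the Stiefel manifold of linear isometric embeddings $\varphi:\R^n\to\R^N$, which is
$(N-n-1)$-connected. Given a family $B_V$, put $A_\varphi=\varphi^{-1}(B_{\varphi(\R^n)})$. Take $d$
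from the second result for $K=\Gamma_p$. The map $\varphi\mapsto\pi_n^d(h_{A_\varphi})$ to $P_n^d$ is
equivariant. If $N$ is large enough in terms of $n$, $p$ and $d$, it takes a value that is
$P$-invariant, and hence $\Gamma_p$-invariant. The corresponding $A_\varphi$ is $\eps$-close to a
$\Gamma_p$-invariant convex set. So $\Gamma_p$ is forced, and so are its conjugates and their subgroups.
If the bodies are origin-symmetric, this value is also an even function, and we argue in the same way
with $K=\pm\Gamma_p$.
\end{proof}

\begin{remark}
Theorems \ref{main}--\ref{forced} also hold for the Grassmannian of oriented subspaces. The families
and coverings that we have constructed can be pulled back to it. In the last step of the proof above, one
needs $P\subset SO(n)$. This is so for odd $p$. For $p=2$ take $P=\Gamma_2\cap SO(n)$. This group is
2-toral and has the same orbits as $\Gamma_2$, since every vector is fixed by a reflection belonging
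to $\Gamma_0$.
\end{remark}

\section{Even polynomials}\label{poly}

We close with an application to polynomials. A {\it field of forms} of degree $d$ on $G(n,N)$ is a
continuous choice of a homogeneous polynomial of degree $d$ on every $V\in G(n,N)$. For even $d$,
call a form {\it round} if it is a scalar multiple of $|x|^d$. Dol'nikov and Karasev \cite{DK} studied
when every field must be round somewhere, and proved the ``if'' part of the following theorem.

\begin{theorem}\label{forms}
Let $n\ge3$, and let $d\ge2$ be even. Consider the following property: for every $s$ there is $N$ such
that any $s$ fields of forms of degree $d$ on $G(n,N)$ are simultaneously round on some subspace.
This property holds if and only if $d=2$ and $n$ is twice a prime power.

Furthermore, if $d\ge n^7$, then for every $N\ge n$ there is a single field of forms of degree $d$ on
$G(n,N)$ that is nowhere round.
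\end{theorem}

\begin{proof}
For $d=2$ and $n$ twice a prime power, the property is \cite[Theorem 3]{DK}. In all other cases,
every $\Gamma_p$ preserves a form $f_p$ of degree $d$ that is not round. If $d\ge4$, take the form
\eqref{q} of the coordinate splitting. If $d=2$, take the squared length of the projection to a proper
non-zero $\Gamma_p$-invariant subspace. For odd $n$ the coordinate line is such a subspace. For even $n$
one exists because $m$ is not a power of $p$, so that $\Sigma_p$ is not transitive on the planes.

Now send a point $(t_1g_1\Gamma_{p_1},\dots,t_sg_s\Gamma_{p_s})$ of $\Lambda^{(s)}$ to the $s$ forms
$t_ig_if_{p_i}$. At least one of them is not round. By Lemma \ref{sylow}, this gives $s=s(n)$ fields on
every $G(n,N)$ that are never simultaneously round.

For the last statement we use the product trick of \cite[Lemma 1.1]{BIT}. With $r$ as in
Proposition \ref{genus}, we have $4r\le d$. Send $(t_1\sigma_1,\dots,t_r\sigma_r)\in F^{(r)}$ to the
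non-zero form
$$
 |x|^{d-4r}\prod_{i=1}^r\big(|x|^4+t_i\,q_{\sigma_i,4}(x)\big).
$$
The polynomial $|x|^2$ is irreducible. So if this form were round, each factor would be round by unique
factorization. But a factor with $t_i>0$ is not round. The section from Proposition \ref{genus}
therefore gives the required field.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} T. Bartsch, {\it Topological methods for variational problems with symmetries}.
Lecture Notes in Math. 1560, Springer, 1993.

\bibitem{BG} J. Becker, D. Gottlieb, {\it The transfer map and fiber bundles}.
Topology 14 (1975), 1--12.

\bibitem{Br} G. Bredon, {\it Introduction to compact transformation groups}.
Academic Press, 1972.

\bibitem{BIT} D. Burago, S. Ivanov, S. Tabachnikov, {\it Topological aspects of the Dvoretzky Theorem}.
J. Topol. Anal. 2 (2010), 453--467; arXiv:0907.5041.

\bibitem{CM} M. Clapp, W. Marzantowicz, {\it Essential equivariant maps and Borsuk--Ulam theorems}.
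J. London Math. Soc. 61 (2000), 950--960.

\bibitem{DK} V. Dol'nikov, R. Karasev, {\it Dvoretzky type theorems for multivariate polynomials and
sections of convex bodies}. Geom. Funct. Anal. 21 (2011), 301--318; arXiv:1009.0392.

\bibitem{Dv} A. Dvoretzky, {\it Some results on convex bodies and Banach spaces}.
Proc. Internat. Sympos. Linear Spaces (Jerusalem, 1960), 1961, 123--160.

\bibitem{Il} S. Illman, {\it Restricting the transformation group in equivariant CW complexes}.
Osaka J. Math. 27 (1990), 191--206.

\bibitem{JMO} S. Jackowski, J. McClure, R. Oliver, {\it Homotopy classification of self-maps of $BG$
via $G$-actions, I, II}. Ann. of Math. 135 (1992), 183--270.

\bibitem{KM} B. Klartag, S. Moshe, {\it A polynomial bound in Dvoretzky's theorem}.
arXiv:2610.03204.

\bibitem{KN} B. Klartag, T. Novikov, {\it A weak version of the $\eps$-Dvoretzky conjecture for
normed spaces}. arXiv:2206.13273.

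\bibitem{LN} I. Leary, B. Nucinkis, {\it On groups acting on contractible spaces with stabilizers of
prime power order}. arXiv:0903.1189.

\bibitem{Mi} V. Milman, {\it A few observations on the connections between local theory and some other
fields}. Lecture Notes in Math. 1317, Springer, 1988, 283--289.

\bibitem{MS} V. Milman, G. Schechtman, {\it An ``isomorphic'' version of Dvoretzky's theorem, II}.
In: Convex Geometric Analysis, MSRI Publ. 34, 1998.

\bibitem{Ol} R. Oliver, {\it Smooth compact Lie group actions on disks}.
Math. Z. 149 (1976), 79--96.

\bibitem{Sv} A. \v{S}varc, {\it The genus of a fiber space}.
Amer. Math. Soc. Transl. 55 (1966), 49--140.

\bibitem{Wa} C. T. C. Wall, {\it Finiteness conditions for CW-complexes}.
Ann. of Math. 81 (1965), 56--69.

\end{thebibliography}

\end{document}
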